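\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\Xr}{X_{\mathrm{reg}}}

\title[A volume sphere theorem of optimal order]{A volume sphere theorem of optimal order for CAT(1) homology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a connected CAT($1$) homology $n$-manifold is homeomorphic to a sphere if its volume is at most $c\sqrt n$ times that of the unit sphere, where $c>0$ is an absolute constant.
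The order $\sqrt n$ is optimal, even for Riemannian manifolds.
This determines the growth rate of the constant in Nagano's volume pinching problem, for which the known lower bound was slightly more than $3/2$.
The proof finds two points whose antipodal distance, in the sense of Fujioka, is less than $\pi$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

Under an upper curvature bound, it is small volume that forces a space to be a sphere.
The natural setting for such statements is the class of CAT($1$) spaces.
A complete Riemannian manifold belongs to this class exactly when its sectional curvature is at most $1$ and its injectivity radius is at least $\pi$.
Singular examples arise as spaces of directions, so sphere theorems for them also yield local regularity theorems.
For an $n$-dimensional space $X$ we consider the \textit{volume ratio}
\[v(X):=\Hn(X)/\Hn(\mathbb S^n),\]
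where $\Hn$ is the Hausdorff measure and $\mathbb S^n$ is the unit sphere.

Coghlan and Itokawa \cite{CI} showed that a closed, simply connected, even-dimensional manifold with $0<\sec\le1$ and $v\le3/2$ is homeomorphic to a sphere.
Lytchak and Nagano \cite[8.3]{LN:top} reached the same conclusion for pure-dimensional, compact, geodesically complete CAT($1$) spaces with $v<3/2$; the two-dimensional case is due to Nagano \cite{N:two}.
The number $3/2$ is the volume needed for a \textit{tripod}, a triple of points with mutual distances $\ge\pi$, and it is optimal in that generality.
For CAT($1$) homology $n$-manifolds, Nagano \cite[Theorem 1.2]{N:vol} raised it to $3/2+\delta_n$, where $\delta_n>0$ comes from a compactness argument.
He then asked for the best constant and for the spaces in the critical case \cite[Problem 1.1]{N:vol}.

Let $R_n$ ($n\ge2$) be the supremum of all $R$ such that every connected CAT($1$) homology $n$-manifold with $v\le R$ is homeomorphic to $\mathbb S^n$.
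The upper bounds for $R_n$ given in \cite{N:vol} come from projective spaces and are exponential in $n$.
We know of no lower bound better than $3/2+\delta_n$, even if only Riemannian manifolds are allowed.
Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $n\ge2$, any connected CAT($1$) homology $n$-manifold $X$ with $v(X)\le c\sqrt n$ is homeomorphic to $\mathbb S^n$.
\end{thm}

\begin{ex}\label{ex:tube}
Let $X$ be the quotient of $\mathbb S^{n-1}\times\mathbb R$ by the group generated by $(\theta,t)\mapsto(-\theta,t+\sqrt3\pi)$.
For $n=2$ this is the hexagonal torus.
The product has $\sec\le1$ and injectivity radius $\pi$, and every nontrivial element of the group moves every point by at least $2\pi$.
Hence $X$ is a CAT($1$) manifold with infinite fundamental group.
By \eqref{eq:sigma} below,
\[v(X)=\sqrt3\pi\,\mathcal H^{n-1}(\mathbb S^{n-1})/\Hn(\mathbb S^n)\le\sqrt{3\pi n/2}.\]
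\end{ex}

The theorem and the example together give the order of $R_n$.

\begin{cor}\label{cor:order}
For every $n\ge2$ we have $c\sqrt n\le R_n\le\sqrt{3\pi n/2}$.
The same bounds hold for the corresponding constant for Riemannian manifolds.
\end{cor}

\begin{rem}
We do not find the exact value of $R_n$.
Our constant $c$ is effective but extremely small, so Theorem \ref{thm:main} improves on \cite{N:vol} only in very high dimensions.
We do not know whether Example \ref{ex:tube} is extremal for large $n$.
\end{rem}

\begin{rem}
Connectedness is not explicitly required in \cite[Problem 1.1]{N:vol}, although it appears to be intended.
Without it, Theorem \ref{thm:main} gives the exact answer as soon as $c\sqrt n\ge2$.
Indeed, each component has $v\ge1$, with equality only for $\mathbb S^n$ (see \cite[\S1.1]{N:vol}).
Thus the constant equals $2$, and the only spaces with $v=2$ that are not topological spheres are disjoint unions of two unit spheres.
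\end{rem}

Above the ratio $3/2$ one cannot hope to exclude tripods, as the join of $\mathbb S^{n-2}$ with a circle of length $\ge3\pi$ shows.
We use instead the quantity on which Fujioka \cite{F} based his theory of noncritical maps.

\begin{dfn}[\cite{F}]
Let $X$ be a compact, geodesically complete CAT($1$) space and put $d(x,y):=\min\{|xy|,\pi\}$.
The \textit{antipodal distance} of $\xi,\eta\in X$ is
\[\overline{|\xi\eta|}:=\max_{x\in X}\bigl(d(\xi,x)+d(\eta,x)\bigr)-\pi.\]
\end{dfn}

Thus $\overline{|\xi\eta|}=\pi$ if and only if $\xi$ and $\eta$ have a common \textit{antipode}, that is, a point at distance $\ge\pi$ from both.
It was observed in \cite[Example 1.5]{F}, following \cite[8.2]{LN:top}, that a single pair with $\overline{|\xi\eta|}<\pi$ makes a homology manifold a homotopy sphere.
We prove that a volume bound produces such a pair.

\begin{thm}\label{thm:ant}
There is an absolute constant $c_0>0$ such that, for every $n\ge2$, any connected CAT($1$) homology $n$-manifold $X$ with $v(X)\le c_0\sqrt n$ is simply connected and contains points $\xi,\eta$ with $\overline{|\xi\eta|}<\pi$.
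\end{thm}

For the fundamental group alone we obtain an explicit bound, which is within a factor $2\sqrt3$ of Example \ref{ex:tube} in every dimension.

\begin{thm}\label{thm:pi}
If a connected CAT($1$) homology $n$-manifold $X$, $n\ge2$, is not simply connected, then
\[\Hn(X)\ge\frac12\Hn(\mathbb S^n)+\frac\pi2\mathcal H^{n-1}(\mathbb S^{n-1}).\]
\end{thm}

The next corollary replaces the constants in \cite{CI} and \cite[Theorem 1.3]{N:vol} by ones that tend to infinity with the dimension.

\begin{cor}\label{cor:app}
Let $c$ be as in Theorem \ref{thm:main} and $n\ge3$.
\begin{enumerate}
\item If $n$ is even, a closed, simply connected Riemannian $n$-manifold with $0<\sec\le1$ and $v\le c\sqrt n$ is homeomorphic to $\mathbb S^n$.
\item Let $X$ be a proper CAT($\kappa$) homology $n$-manifold.
Suppose that every point is the center of a ball whose volume is at most $c\sqrt{n-1}$ times that of the ball of the same radius in the $n$-dimensional model space of curvature $\kappa$, the radius being less than the diameter of that space.
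Then $X$ is a topological manifold.
\end{enumerate}
\end{cor}

Here is the outline of the proof of Theorem \ref{thm:ant} and of the paper.
Sections \ref{sec:nac} and \ref{sec:pre} contain notation and known facts.
Suppose that the antipodal distance is identically $\pi$.
In Sec.\ \ref{sec:ant} we find a point $z$ such that the normalized volume outside $B(z,\pi/2+t)$ is at least about $e^{-Cnt^4}$ for small $t$, whereas on the sphere it is about $e^{-nt^2/2}$.
This step extends geodesics through almost antipodes of $z$ and then uses a second moment argument modeled on Sudakov's minoration for Gaussian processes.
In Sec.\ \ref{sec:dec} we show that such a heavy tail is possible only if a definite amount of volume lies at a definite distance from $B(z,\pi/2)$.
Here we adapt the heat kernel comparison of \cite{DGM}, \cite{CY}, Barta's supersolution method, and the iteration of Gromov and Milman \cite{GM}.
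In Sec.\ \ref{sec:gro} we show that this in turn requires a volume ratio of order $\sqrt n$, and we complete the proofs.
The main tool there is a symmetry of the Jacobians of logarithmic maps.
It is classical for Riemannian manifolds, and it serves as a substitute for Santal\'o's formula as used by Croke \cite{Cr}.

\section{Notation and conventions}\label{sec:nac}

The distance is written $|xy|$, and $B(x,r)$ and $\bar B(x,r)$ are the open and closed balls.
We put
\[d_x(y)=d(x,y):=\min\{|xy|,\pi\},\qquad u_x(y)=u(x,y):=\cos d(x,y).\]
The space of directions and the tangent cone at $x$ are $\Sigma_x$ and $T_x$.
For $0<|xy|<\pi$, the direction of the shortest path $xy$ is $y'_x\in\Sigma_x$.
A term containing such a direction and the factor $\sin d(x,y)$ is read as zero when $d(x,y)\in\{0,\pi\}$.

We write $\sigma_n:=\Hn(\mathbb S^n)$ and $m:=\Hn/\sigma_n$, so that $v=v(X)=m(X)$.
The $m$-measure of a ball of radius $r$ in $\mathbb S^n$ is denoted by $V(r)$.
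Integrals with no measure indicated are taken with respect to $\Hn$.
An \textit{absolute} constant depends neither on the space nor on its dimension.

From now on $X$ is a connected CAT($1$) homology $n$-manifold, $n\ge2$.
In particular $X$ is complete and locally compact, and its local homology groups are those of $\mathbb R^n$.
We equip $X$ with its length metric, which changes neither $d$ nor $\Hn$.
Then $X$ is proper and geodesic.

\section{Preliminaries}\label{sec:pre}

\subsection{CAT(1) homology manifolds}\label{sec:hom}

General references are \cite{BH}, \cite{LN:geod}, and \cite{LN:top}.
The space $X$ is an ANR, and its open balls of radius $\pi$ are contractible.
It is geodesically complete, so a shortest path of length $<\pi$ extends to one of length $\pi$.
Each $\Sigma_x$ is a compact CAT($1$) homology $(n-1)$-manifold with the homology of $\mathbb S^{n-1}$ (\cite[3.1, 3.4]{LN:top}).
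If all $\Sigma_x$ are homotopy equivalent to $\mathbb S^{n-1}$, then $X$ is a topological manifold (\cite[1.1]{LN:top}).
These two facts about $\Sigma_x$ hold for any upper curvature bound.

Triangle comparison and the triangle inequality give, for all $x,y,z\in X$,
\begin{equation}\label{eq:hinge}
u(y,z)\le u(x,y)u(x,z)+\sin d(x,y)\sin d(x,z)\cos|y'_xz'_x|.
\end{equation}
Let $w$ lie on a shortest path $pq$ of length $<\pi$.
Applying \eqref{eq:hinge} twice at $w$, where adjacent angles have sum $\ge\pi$, we get
\begin{equation}\label{eq:conc}
\sin|pq|\,u_z(w)\ge\sin|wq|\,u_z(p)+\sin|pw|\,u_z(q).
\end{equation}

The ratio $m(\bar B(x,r))/V(r)$ is nondecreasing on $(0,\pi)$ and is bounded below both by $1$ and by $v(\Sigma_x)$ (\cite[3.1, 3.2, 3.6]{N:vol}).
Consequently $X$ is compact if $v<\infty$, and then
\begin{equation}\label{eq:vol}
V(r)\le m(B(x,r))\le m(\bar B(x,r))\le vV(r),\qquad v(\Sigma_x)\le v
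\end{equation}
for $0<r\le\pi$.

\subsection{Calculus on the regular set}\label{sec:cal}

Let $\Xr$ be the set of points $x$ such that $T_x$ is isometric to $\mathbb R^n$.

\begin{lem}\label{lem:reg}
The complement of $\Xr$ has Hausdorff dimension $\le n-2$.
The set $\Xr$ is dense and connected.
\end{lem}

\begin{proof}
The points at which $T_x$ does not split off $\mathbb R^{n-1}$ form a set of Hausdorff dimension $\le n-2$ (\cite[1.6]{LN:geod}).
At any other point, $\Sigma_x$ is the join of $\mathbb S^{n-2}$ and a finite set.
This set has two elements because $\Sigma_x$ has the homology of a sphere.
This proves the first claim, and density follows.

If $\Xr$ were disconnected, some closed set $K\subset X\setminus\Xr$ would separate $X$.
But $\dim K\le n-2$, so Poincar\'e duality (\cite[V.9]{Br}) gives $H_1(X,X\setminus K;\mathbb Z_2)\cong H^{n-1}_c(K;\mathbb Z_2)=0$, a contradiction.
\end{proof}

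A function $f$ is \textit{differentiable} at $x\in\Xr$, with gradient $\nabla f(x)\in T_x$, if
\[f(y)=f(x)+|xy|\langle\nabla f(x),y'_x\rangle+o(|xy|).\]
By the first variation formula, every $u_y$ is differentiable at every $x\in\Xr$, with
\begin{equation}\label{eq:grad}
\nabla u_y(x)=\sin d(x,y)\,y'_x,\qquad|\nabla u_y|^2=1-u_y^2.
\end{equation}
Near each regular point, suitable $n$ distance functions define a bi-Lipschitz open embedding into $\mathbb R^n$ (\cite[11.2]{LN:geod}, \cite[1.6]{F}).
Such a chart has an invertible linear differential at every regular point of its domain.
Let $M\supset\Xr$ be the union of these domains.
In the charts, Rademacher's theorem and the area formula (\cite{Ki}) apply to Lipschitz maps on $X$, with norms and Jacobians computed in the Euclidean spaces $T_x$.

Suppose that $X$ is simply connected.
Then it is orientable, and an orientation of $X$ orients $M$ and every $T_x$, $x\in\Xr$.
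For a compactly supported Lipschitz function $f$, a Lipschitz map $L:X\to\mathbb S^n$, and a smooth $(n-1)$-form $\beta$ on $\mathbb S^n$, we have
\begin{equation}\label{eq:stokes}
\int_XfL^*d\beta=-\int_Xdf\wedge L^*\beta.
\end{equation}
If the support of $f$ lies in $M$, this is the Stokes formula in Lipschitz charts.
In general, cover the part of the support outside $M$ by finitely many balls $B(x_i,r_i)$ with $\sum r_i^{n-1}$ arbitrarily small, using Lemma \ref{lem:reg}.
By volume monotonicity, $\Hn(B(x_i,2r_i))=O(r_i^n)$ uniformly.
Hence the usual cutoff function for these balls has gradient of arbitrarily small $L^1$-norm, and \eqref{eq:stokes} follows in the limit.

\subsection{The unit sphere}

We use the elementary estimates
\begin{gather}
\sqrt{(n-1)/2\pi}\le\sigma_{n-1}/\sigma_n\le\sqrt{n/2\pi},\label{eq:sigma}\\
(\pi n)^{-1}\sin^nr\le V(r)\le\sin^nr\qquad(0\le r\le\pi/2).\label{eq:cap}
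\end{gather}
By the spherical isoperimetric inequality, the Cheeger constant of $\mathbb S^n$ is $2\sigma_{n-1}/\sigma_n$.
Thus a function $N$ of bounded variation with median $k$ satisfies
\begin{equation}\label{eq:cheeger}
\frac1{\sigma_n}\int_{\mathbb S^n}|N-k|\le\frac{|DN|(\mathbb S^n)}{2\sigma_{n-1}}.
\end{equation}

On functions of the variable $u=u_o$, where $o\in\mathbb S^n$, the Laplacian acts as
\[\mathcal Lg:=(1-u^2)g''-nug'.\]
Let $p_t(u)$ be the heat kernel of $\mathbb S^n$ with respect to $m$.
For $t>0$ it is smooth, positive, and nondecreasing on $[-1,1]$ (see \cite{CY}), and $\partial_tp_t=\mathcal Lp_t$.
The $j$-th eigenvalue is $j(j+n-1)\ge jn$ and has multiplicity at most $\binom{n+j}j$.
Therefore
\begin{equation}\label{eq:heat}
p_t\le p_t(1)\le(1-e^{-nt})^{-n-1}.
\end{equation}

\section{Antipodal sets}\label{sec:ant}

The goal of this section is the following lower bound for the volume far from a suitable point.

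\begin{prop}\label{prop:low}
There are absolute constants $\alpha,c_1\in(0,1)$ and $n_1$ with the following property.
Suppose that $n\ge n_1$, $v\le n$, and $\overline{|\xi\eta|}=\pi$ for all $\xi,\eta\in X$.
Then there exists $z\in\Xr$ such that
\[m\{u_z\le-\alpha s\}\ge c_1n^{-4}e^{-8ns^4}\qquad\text{for all }0<s\le1/2.\]
\end{prop}

We keep the assumptions of the proposition throughout the section and take $n$ as large as needed.
Set
\[\delta:=1/100,\qquad\alpha:=\cos\delta-\cos2\delta.\]
First we find a point with many almost antipodes.

\begin{lem}\label{lem:count}
There exists $z\in\Xr$ such that $A:=X\setminus B(z,\pi-\delta)$ satisfies $m(A)\ge V(\delta/2)^{1/2}$.
\end{lem}

\begin{proof}
Let $\{z_i\}$ be a maximal $\delta$-separated subset of $\Xr$.
By \eqref{eq:vol} it has at most $v/V(\delta/2)$ elements, and the balls $\bar B(z_i,\delta)$ cover $X$.
Put $A_i:=X\setminus B(z_i,\pi-\delta)$.
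Any two points have a common antipode, which lies in one of these balls.
Hence the sets $A_i\times A_i$ cover $X\times X$, and $v^2\le\sum m(A_i)^2$.
The claim follows since $v\ge1$.
\end{proof}

On $\mathbb S^n$ the corresponding set has volume $V(\delta)$, which is exponentially smaller.
We use this excess to construct a measure that stays a definite distance away from $B(z,\pi/2)$ and whose points are nevertheless rarely much closer than $\pi/2$ to each other.

\begin{lem}\label{lem:spread}
There is a Borel probability measure $\nu$ supported in $\{u_z\le-\alpha\}$ such that
\[\nu\{u_{y_0}\ge q\}\le C_1e^{-nq^2/8}\]
for all $y_0$ in the support of $\nu$ and $0<q\le1$, where $C_1\ge2$ is an absolute constant.
\end{lem}

\begin{proof}
Put $k:=n/4$ and consider
\[Q(b,\rho):=\frac{m(A\cap\bar B(b,\rho))}{\sin^k\rho},\qquad b\in X,\quad0<\rho\le\pi/2.\]
This function is upper semicontinuous, and $Q(b,\rho)\le v\sin^{3n/4}\rho$ by \eqref{eq:vol} and \eqref{eq:cap}.
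Hence it attains its maximum.
Let $(b,\rho)$ be a maximum point.

By Fubini's theorem $\int Q(x,\pi/2)\,dm(x)\ge m(A)/2$, so $Q(b,\rho)\ge m(A)/2v$.
Together with Lemma \ref{lem:count} and $v\le n$, this gives
\[\sin^{3n/4}\rho\ge\frac{\sin^{n/2}(\delta/2)}{2n^2\sqrt{\pi n}}.\]
Since $\sin^{2/3}(\delta/2)>0.029$, for large $n$ we obtain
\begin{equation}\label{eq:rho}
(1-1/k)\sin\rho\ge\sin2\delta.
\end{equation}
Define
\[E:=\{w\in A\cap\bar B(b,\rho)\mid\sin|bw|\ge(1-1/k)\sin\rho\}.\]
By the maximality of $Q$ and $(1-1/k)^k<1/2$, the set $E$ carries at least half of the measure of $A\cap\bar B(b,\rho)$.

For $w\in E$, extend the shortest path $bw$ to a shortest path of length $\pi/2$ and call its endpoint $y(w)$.
The pairs consisting of a point of $E$ and a possible endpoint form a compact set, so $y$ can be chosen to be a Borel map.
Let $\nu$ be the image of $m|_E/m(E)$ under $y$.
By \eqref{eq:conc} and \eqref{eq:rho},
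\[\sin|bw|\,u_z(y(w))\le u_z(w)-\cos|bw|\,u_z(b)\le-\cos\delta+\cos2\delta=-\alpha.\]
Thus $\nu$ is supported in $\{u_z\le-\alpha\}\cap\{|b\cdot|=\pi/2\}$.

Fix $y_0$ with $|by_0|=\pi/2$ and $0<q\le1$.
Put $\lambda:=(\cos^2\rho+q^2\sin^2\rho)^{1/2}$, and let $p$ be the point on $by_0$ with
\[\cos|bp|=\lambda^{-1}\cos\rho,\qquad\sin|bp|=\lambda^{-1}q\sin\rho.\]
Suppose that $w\in E$ and $u(y_0,y(w))\ge q$.
The comparison triangle of $b$, $y_0$, $y(w)$ has angle $|y_0y(w)|$ at $b$.
Hence
\[u(p,w)\ge\cos|bp|\cos|bw|+q\sin|bp|\sin|bw|\ge(1-1/k)\lambda.\]
Therefore all such $w$ lie in a ball $\bar B(p,\rho')$ with $0<\rho'<\pi/2$ and
\[\sin^2\rho'\le1-\lambda^2+2/k=(1-q^2)\sin^2\rho+2/k.\]
Since $Q(p,\rho')\le Q(b,\rho)$, we conclude that
\[\nu\{u_{y_0}\ge q\}\le2\Bigl(1-q^2+\frac2{k\sin^2\rho}\Bigr)^{k/2}\le2\exp\Bigl(\frac1{\sin^22\delta}-\frac{nq^2}8\Bigr).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
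Let $r:=\arccos s<\pi/2$.
For $y$ with $u_z(y)<0$, set
\[H(y):=\bar B(y,r)\cap\{u_z\le su_z(y)\}.\]
We claim that $m(H(y))\ge V(r)/2$.
If $y\in\Xr$, the map $x\mapsto(u(y,x),\sin d(y,x)\,x'_y)$ sends $X$ onto the unit sphere of $\mathbb R\oplus T_y$ and is $1$-Lipschitz by \eqref{eq:hinge}.
Again by \eqref{eq:hinge}, $H(y)$ contains all $x\in\bar B(y,r)$ with $|x'_yz'_y|\ge\pi/2$, and it contains the whole ball if $|yz|\ge\pi$.
So the image of $H(y)$ contains half of a ball of radius $r$, which proves the claim for regular $y$.
The general case follows by approximation, because $m(H(y))$ is upper semicontinuous in $y$.

Next we bound the overlaps.
Suppose $x\in\bar B(y_0,r)\cap\bar B(y_1,r)$.
Let $p$ be the midpoint of $y_0y_1$ and $q:=\max\{u(y_0,y_1),0\}$.
By \eqref{eq:conc} we have $u(p,x)\ge s/\cos(|y_0y_1|/2)>0$, and hence $u(p,x)^2\ge2s^2/(1+q)\ge2s^2(1-q)$.
Now \eqref{eq:vol}, \eqref{eq:cap}, and $(1-s^2)^2\ge1/2$ give
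\[m(H(y_0)\cap H(y_1))\le v(1-2s^2+2s^2q)^{n/2}\le n(1-s^2)^ne^{2ns^2q}.\]

Let $F(x):=\nu\{y\mid x\in H(y)\}$.
This function vanishes outside $\{u_z\le-\alpha s\}$, and
\[\int F\,dm\ge\frac{V(r)}2\ge\frac{(1-s^2)^{n/2}}{2\pi n}.\]
By Lemma \ref{lem:spread} and the inequality $2s^2q-q^2/8\le8s^4$,
\begin{align*}
\int F^2\,dm&\le n(1-s^2)^n\Bigl(1+2ns^2C_1\int_0^1e^{2ns^2q-nq^2/8}\,dq\Bigr)\\
&\le C_1n^2(1-s^2)^ne^{8ns^4}.
\end{align*}
The proposition follows from $m\{F>0\}\ge(\int F\,dm)^2/\int F^2\,dm$.
\end{proof}

\section{Decay of volume}\label{sec:dec}

In this section $X$ is compact, but no upper bound on $v$ is assumed.
We show that once the volume outside a ball is below an absolute threshold, it decays too fast to be compatible with Proposition \ref{prop:low}.

\begin{prop}\label{prop:dec}
If $m(X\setminus B(z,r))\le e^{-5}$, then for every $0<\varepsilon\le1$,
\[m\bigl(X\setminus B(z,r+20\varepsilon^{1/3})\bigr)\le e^{-\varepsilon n}.\]
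\end{prop}

We start with a weak form of the Laplacian comparison.

\begin{lem}\label{lem:lap}
Let $y\in X$, let $g$ be smooth and nondecreasing on $[-1,1]$, and let $\varphi\ge0$ be a Lipschitz function on $X$.
Then
\[\int\langle\nabla\varphi,\nabla g(u_y)\rangle\,dm\ge-\int\varphi\,(\mathcal Lg)(u_y)\,dm.\]
\end{lem}

\begin{proof}
For $x\in B:=B(y,\pi)$ and $t\ge0$, let $\Phi_t(x)$ be the point on $yx$ with
\[\tan(|y\Phi_t(x)|/2)=e^{-t}\tan(|yx|/2).\]
On $\mathbb S^n$ this map is conformal with factor $(\cosh t+u_y\sinh t)^{-1}$.
By triangle comparison, the same expression bounds the local Lipschitz constant of $\Phi_t$ on $B$.
Moreover $\Phi_t(B)=B$ by geodesic completeness.
Therefore
\[\int_B\varphi\,dm\le\int_B(\varphi\circ\Phi_t)(\cosh t+u_y\sinh t)^{-n}\,dm.\]
At a regular point, the initial velocity of $\Phi_t$ is $\nabla u_y$.
Differentiating at $t=0$ by dominated convergence, we obtain
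\[\int\langle\nabla\varphi,\nabla u_y\rangle\,dm\ge n\int\varphi u_y\,dm\]
with both integrals taken over $B$.
The inequality persists over $X$, since $u_y=-1$ and $\nabla u_y=0$ outside $B$.
Now replace $\varphi$ by $\varphi g'(u_y)$ and use \eqref{eq:grad}.
\end{proof}

From this we derive a Faber--Krahn inequality.
Only the heat kernel of the sphere is needed, not that of $X$.

\begin{lem}\label{lem:fk}
Let $5\le\ell\le n$ and let $f\ge0$ be a Lipschitz function with $m\{f>0\}\le e^{-\ell}$.
Then
\[\int|\nabla f|^2\,dm\ge\frac{n\ell}{6\log(12n/\ell)}\int f^2\,dm.\]
\end{lem}

\begin{proof}
We may assume $f\not\equiv0$.
Define $T$ and $\lambda$ by $e^{-nT}=\ell/12n$ and $\lambda T=\ell/3$, and put
\[K_t(x):=\int p_t(u(x,y))f(y)\,dm(y).\]
By \eqref{eq:heat} we have $p_T\le e^{\ell/3}$, and hence
\[e^{\lambda T}K_T\le b:=e^{2\ell/3}\int f\,dm.\]
Fix $\varepsilon>0$.
The kernel $p_t$ is a nonincreasing function of the distance.
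So, by \eqref{eq:vol}, its integral over a small ball around $x$ is at least the corresponding integral on $\mathbb S^n$, which tends to $1$ as $t\to0$.
Hence there is $\tau\in(0,T)$ such that $K_\tau\ge f-\varepsilon$ on $X$.

The function $w:=\int_\tau^Te^{\lambda t}K_t\,dt$ is positive and Lipschitz.
For any Lipschitz $\varphi\ge0$, Lemma \ref{lem:lap} and integration by parts in $t$ yield
\begin{align*}
\int\langle\nabla\varphi,\nabla w\rangle\,dm&\ge\int\varphi\,(\lambda w+e^{\lambda\tau}K_\tau-e^{\lambda T}K_T)\,dm\\
&\ge\int\varphi\,(\lambda w+f-\varepsilon-b)\,dm.
\end{align*}
Take $\varphi:=h^2/w$, where $h:=(f-b-\varepsilon)_+$.
Since $\langle\nabla\varphi,\nabla w\rangle\le|\nabla h|^2\le|\nabla f|^2$ almost everywhere, letting $\varepsilon\to0$ gives
\[\int|\nabla f|^2\,dm\ge\lambda\int(f-b)_+^2\,dm\ge\lambda\int(f^2-2bf)\,dm.\]
By the Cauchy--Schwarz inequality, $2b\int f\,dm\le2e^{-\ell/3}\int f^2\,dm\le\frac12\int f^2\,dm$.
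Since $\lambda/2$ is the constant in the statement, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
The function $G(x):=(6e\,x^{-1}\log(12/x))^{1/2}$ is decreasing on $(0,1]$ and satisfies $G(x)\le6.5\,x^{-2/3}$ there.
Suppose that $m(X\setminus B(z,\rho))\le e^{-\ell}$, where $5\le\ell\le n$, and put $s_\ell:=G(\ell/n)/n$.
Lemma \ref{lem:fk}, applied to $f=\min\{1,(|z\cdot|-\rho)_+/s_\ell\}$, shows that
\[m(X\setminus B(z,\rho+s_\ell))\le e^{-\ell-1}.\]
Start from $\rho=r$ and repeat this step for all integers $\ell$ with $5\le\ell<\varepsilon n$.
The radius increases in total by at most $\int_0^\varepsilon G(x)\,dx\le20\varepsilon^{1/3}$.
\end{proof}

\section{Growth of metric balls}\label{sec:gro}

In this section we verify the hypothesis of Proposition \ref{prop:dec} for a radius close to $\pi/2$ and then prove the results of the introduction.
Until the end of the proof of Proposition \ref{prop:tail}, we assume that $X$ is simply connected and oriented.
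It need not be compact unless we say so.

For $x\in\Xr$, let $\mathbb S_x$ be the unit sphere of $\mathbb R\oplus T_x$.
We orient it by identifying its tangent space at the pole $(1,0)$ with $T_x$, and denote its volume form by $\omega$.
Consider the logarithmic map already used in Sec.\ \ref{sec:ant},
\[L_x:X\to\mathbb S_x,\qquad L_x(y):=(u(x,y),\sin d(x,y)\,y'_x).\]
It is surjective, $1$-Lipschitz, and constant outside $B(x,\pi)$.
Its signed Jacobian $J_x$ therefore satisfies $|J_x|\le1$ and vanishes almost everywhere outside $B(x,\pi)$.
For a bounded Borel function $f$ on $X$ we define
\[Pf(x):=\frac1{\sigma_n}\int fJ_x,\qquad x\in\Xr.\]
Applying \eqref{eq:stokes} to $\beta=\iota_Y\omega$, we see that
\begin{equation}\label{eq:div}
\Bigl|\int f\cdot(\dv Y\circ L_x)\,J_x\Bigr|\le\int|\nabla f|\,|Y\circ L_x|
\end{equation}
for every compactly supported Lipschitz function $f$ and every smooth vector field $Y$ on $\mathbb S_x$.

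\begin{lem}\label{lem:log}
\begin{enumerate}
\item $\int(\chi\circ L_x)J_x=\int_{\mathbb S_x}\chi$ for every bounded Borel function $\chi$ on $\mathbb S_x$.
\item $Pf$ is continuous on $\Xr$.
\item $J_x(y)=J_y(x)$ for almost every $(x,y)\in X\times X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply \eqref{eq:stokes} with $f=1$ on $\bar B(x,\pi)$.
By the area formula, it shows that the number of preimages under $L_x$, counted with the sign of $J_x$, is almost everywhere constant.
The only preimage of the pole is $x$, and the differential of $L_x$ at $x$ is the identity.
Hence the local degree there is $1$, and so is the constant.

(2) Let $x_i\to x$ in $\Xr$, and identify $T_{x_i}$ with $T_x$ by orientation-preserving isometries.
After passing to a subsequence, $L_{x_i}$ converges uniformly to a surjective map $L$ with first coordinate $u_x$.
By the upper semicontinuity of angles,
\[L(y)=(u(x,y),\sin d(x,y)\,I(y'_x))\]
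for some surjective $1$-Lipschitz map $I:\Sigma_x\to\Sigma_x$.
Such a self-map of a compact metric space is an isometry.
By the weak continuity of Jacobians in the charts and the bound $|J_{x_i}|\le1$, the functions $J_{x_i}$ converge weakly-$*$ in $L^\infty$ to $(\det I)J_x$.
Part (1) forces $\det I=1$, and (2) follows.

(3) Regard $u$ as a Lipschitz function of $(x^1,\dots,x^n,y^1,\dots,y^n)$ in a product of two positively oriented charts.
By \eqref{eq:grad}, for regular $x$ the map $y\mapsto\nabla u_y(x)$ is the composition of $L_x$ and the projection $\mathbb S_x\to T_x$.
It is therefore $1$-Lipschitz and has Jacobian $u(x,y)J_x(y)$.
In particular $\partial u/\partial x^i$ is Lipschitz in $y$, uniformly for almost every $x$.
Thus its pointwise derivative in $y^j$ represents the distributional derivative $\partial^2u/\partial x^i\partial y^j$.
If $j(x)$ and $j(y)$ are the Jacobians of the two charts, we obtain
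\[u(x,y)J_x(y)=j(x)j(y)\det\Bigl(\frac{\partial^2u}{\partial x^i\partial y^j}\Bigr)\]
almost everywhere.
Distributional derivatives commute, so the right-hand side also equals $u(x,y)J_y(x)$.
Finally, $\{u=0\}$ is a null set because $\nabla u_y\neq0$ on it.
\end{proof}

Fix $z\in\Xr$.
Let $S(r)$ be the derivative of the monotone function $r\mapsto\Hn(B(z,r))$, which exists for almost every $r$.
At such a radius, the indicator function of $B(z,r)$ is the $L^1$-limit of
\begin{equation}\label{eq:appr}
f_\varepsilon:=\bigl(1-(|z\cdot|-r)_+/\varepsilon\bigr)_+,\qquad\text{and}\quad\limsup_{\varepsilon\to0}\int|\nabla f_\varepsilon|\le S(r).
\end{equation}
The next lemma says that a ball of radius $>\pi/2$ with small boundary covers more than half of the sphere under every logarithmic map.

\begin{lem}\label{lem:half}
Let $\pi/2<r<\pi$ and $S(r)<\sigma_{n-1}$.
Then the indicator function $f$ of $B(z,r)$ satisfies $Pf>1/2$ on $\Xr$.
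\end{lem}

\begin{proof}
For $x\in\Xr$, let $N$ be the function on $\mathbb S_x$ that counts the preimages under $L_x$ lying in $B(z,r)$, with the sign of $J_x$.
It is integer-valued and integrable, and its mean value is $Pf(x)$.
By \eqref{eq:div} and \eqref{eq:appr}, its total variation is at most $S(r)$.
Applying \eqref{eq:cheeger} with an integer median, we find that the distance from $Pf(x)$ to $\mathbb Z$ is less than $1/2$.

Thus $Pf$ never takes the value $1/2$.
It is continuous on the connected set $\Xr$, and $Pf(z)=V(r)>1/2$ by Lemma \ref{lem:log}(1).
\end{proof}

On the other hand, $P$ is weakly close to the identity when the volume is small.

\begin{lem}\label{lem:weak}
If $X$ is compact, then for all Lipschitz functions $f$ and $h$,
\[\Bigl|\int h\,(Pf-f)\Bigr|\le\frac{\pi v}{2(n-1)}\Lip h\int|\nabla f|.\]
\end{lem}

\begin{proof}
Write the points of $\mathbb S_x$ as $(\cos r,\theta\sin r)$ with $\theta\in\Sigma_x$, and put
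\[a(r):=\frac{1-V(r)}{\sigma_{n-1}\sin^{n-1}r},\qquad a(\pi):=0.\]
We have $a(\pi-r)=V(r)/\sigma_nV'(r)$, and $V$ is log-concave because $V'$ is.
Hence $a$ is nonincreasing, and \eqref{eq:vol} gives
\begin{equation}\label{eq:a}
\int a(d_x)\le v\int_0^\pi(1-V(r))\,dr=\frac{\pi v}2.
\end{equation}

We first show that
\begin{equation}\label{eq:green}
Pf(x)-f(x)=-\int a(d(x,y))\,\langle\nabla f(y),x'_y\rangle\,J_x(y)\,d\Hn(y).
\end{equation}
The vector field $a\,\partial_r$ is smooth on $\mathbb S_x\setminus\{r=0\}$ and has divergence $-1/\sigma_n$.
The map $L_x$ sends shortest paths from $x$ isometrically to meridians.
So its differential takes $-x'_y$ to $\partial_r$ for almost every $y\in B(x,\pi)$, and the form $df\wedge L_x^*\iota_{\partial_r}\omega$ has density $-\langle\nabla f(y),x'_y\rangle J_x(y)$.
Let $\chi(r)$ increase smoothly from $0$ to $1$ on $[\varepsilon,2\varepsilon]$, with $\chi'\le2/\varepsilon$.
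By \eqref{eq:stokes} for $\beta=\chi a\,\iota_{\partial_r}\omega$,
\[\frac1{\sigma_n}\int f\chi(d_x)J_x-\int f\cdot(\chi'a)(d_x)J_x=-\int(\chi a)(d_x)\langle\nabla f,x'\rangle J_x.\]
The function $(\chi'a)(d_x)J_x$ is supported in $\bar B(x,2\varepsilon)$ and is bounded in $L^1$ by \eqref{eq:vol}.
Its integral tends to $1$ by Lemma \ref{lem:log}(1).
Letting $\varepsilon\to0$ proves \eqref{eq:green}.

Multiply \eqref{eq:green} by $h(x)$ and integrate.
By \eqref{eq:a} we may change the order of integration, and by Lemma \ref{lem:log}(3) we may replace $J_x(y)$ with $J_y(x)$.
It therefore suffices to prove that
\begin{equation}\label{eq:inner}
\Bigl|\int h(x)\,a(d(y,x))\,\langle e,x'_y\rangle\,J_y(x)\,d\Hn(x)\Bigr|\le\frac{\pi v}{2(n-1)}\Lip h
\end{equation}
for $y\in\Xr$ and any unit vector $e\in T_y$.
On $\mathbb S_y$ consider the vector field
\[Z:=-\frac{a(r)\sin r}{n-1}\bigl(e-\langle e,\theta\rangle\theta\bigr),\]
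which is tangent to the level sets of $r$.
It satisfies
\[\dv Z=a(r)\langle e,\theta\rangle,\qquad|Z|\le\frac{a(r)}{n-1}.\]
Moreover $|Z|=O(r^{2-n})$ as $r\to0$ and $|Z|=O((\pi-r)^2)$ as $r\to\pi$.
Hence cutting $Z$ off at distance $\varepsilon$ from the two poles produces an error $O(\varepsilon)$ in \eqref{eq:div}, and \eqref{eq:div} remains valid for $Y=Z$.
Applied to $h$ and combined with \eqref{eq:a}, it gives \eqref{eq:inner}.
\end{proof}

\begin{prop}\label{prop:tail}
Let $0<t\le1$.
If $X$ is simply connected and $v\le t\sqrt{n-1}/50$, then for every $z\in\Xr$,
\[m(X\setminus B(z,\pi/2+t))\le e^{-5}.\]
\end{prop}

\begin{proof}
The integral of $S$ is at most $v\sigma_n$.
Hence there is $r\in(\pi/2,\pi/2+t/2)$ with $S(r)\le2v\sigma_n/t$, and this is less than $\sigma_{n-1}$ by \eqref{eq:sigma}.
Let $f$ be the indicator function of $B(z,r)$ and $h:=\min\{1,2(|z\cdot|-r)_+/t\}$.
Then $hf=0$, and $Pf>1/2$ by Lemma \ref{lem:half}.
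Applying Lemma \ref{lem:weak} to the functions in \eqref{eq:appr} and passing to the limit, we get
\[\frac12\int h\le\int h\,(Pf-f)\le\frac{\pi v}{2(n-1)}\cdot\frac2t\cdot\frac{2v\sigma_n}t.\]
Since $h=1$ outside $B(z,\pi/2+t)$, it follows that
\[m(X\setminus B(z,\pi/2+t))\le\frac{4\pi v^2}{(n-1)t^2}\le\frac{4\pi}{2500}<e^{-5}.\qedhere\]
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:pi}]
A loop in $X$ of length $<2\pi$ lies in an open ball of radius $\pi$, so it is null-homotopic.
Hence every nontrivial deck transformation of the universal cover $\tilde X$ moves every point by at least $2\pi$.
It follows that a triangle of perimeter $<2\pi$ in $\tilde X$ projects isometrically to $X$.
Thus $\tilde X$ is again a CAT($1$) homology $n$-manifold.

Let $z\in\tilde X$ be a regular point and $z_1\neq z$ a point of its orbit.
For $\pi/2<r<\pi$, the ball $B(z,r)$ is disjoint from $B(z_1,\pi)$, so its indicator function $f$ has $Pf(z_1)=0$.
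By Lemma \ref{lem:half}, $S(r)\ge\sigma_{n-1}$ for almost every such $r$.
Since $B(z,\pi)$ projects injectively to $X$,
\[\Hn(X)\ge\Hn(B(z,\pi/2))+\int_{\pi/2}^\pi S(r)\,dr\ge\frac{\sigma_n}2+\frac\pi2\sigma_{n-1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ant}]
Let $\alpha$, $c_1$, and $n_1$ be as in Proposition \ref{prop:low}.
Fix $s\in(0,1/2]$ so small that
\[20(9s^4)^{1/3}\le t:=\alpha s/2.\]
Next fix $n_0\ge n_1$ such that $c_1n^{-4}>e^{-ns^4}$ for all $n\ge n_0$.
Finally choose $0<c_0\le t/100$ with $c_0\sqrt{n_0}<1$.
All these constants are absolute.

Suppose $v\le c_0\sqrt n$.
Since $v\ge1$, we have $n>n_0$.
Also $v\le t\sqrt{n-1}/50$, so $X$ is simply connected by Theorem \ref{thm:pi} and \eqref{eq:sigma}.
Assume that $\overline{|\xi\eta|}=\pi$ for all $\xi,\eta\in X$, and let $z$ be the point given by Proposition \ref{prop:low}.
The set $\{u_z\le-2t\}$ is disjoint from $B(z,\pi/2+2t)$, and therefore
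\[m(X\setminus B(z,\pi/2+2t))\ge c_1n^{-4}e^{-8ns^4}>e^{-9ns^4}.\]
On the other hand, Proposition \ref{prop:tail} allows us to apply Proposition \ref{prop:dec} with $r=\pi/2+t$ and $\varepsilon=9s^4$.
It shows that the same measure is at most $e^{-9ns^4}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first recall why a space as in the conclusion of Theorem \ref{thm:ant} is a homotopy sphere (cf.\ \cite[Example 1.5]{F}, \cite[8.2]{LN:top}).
It is the union of the contractible open sets $B(\xi,\pi)$ and $B(\eta,\pi)$, so all cup products of classes of positive degree vanish.
By Poincar\'e duality, it has the cohomology of a sphere over every field.
Being a compact, simply connected ANR, it is homotopy equivalent to a sphere.

Set $c:=\min\{c_0/2,1/3\}$ and suppose $v(X)\le c\sqrt n$.
Then $n\ge9$, and \eqref{eq:vol} gives $v(\Sigma_x)\le c_0\sqrt{n-1}$ for every $x\in X$.
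Each $\Sigma_x$ is a connected CAT($1$) homology $(n-1)$-manifold.
By Theorem \ref{thm:ant} and the previous paragraph, $X$ and all $\Sigma_x$ are homotopy spheres.
Hence $X$ is a topological manifold (see Sec.\ \ref{sec:hom}), and it is homeomorphic to $\mathbb S^n$ by the topological Poincar\'e conjecture in dimensions $\ge5$ (\cite{Ne}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:app}]
In (1), the injectivity radius is at least $\pi$ by Klingenberg's theorem, so Theorem \ref{thm:main} applies.
In (2), $v(\Sigma_x)$ is at most the ratio of the volume of a ball around $x$ to that of the model ball (\cite[3.6]{N:vol}).
Thus every $\Sigma_x$ is a sphere by Theorem \ref{thm:main}, and $X$ is a topological manifold by \cite[1.1]{LN:top}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} G. E. Bredon, \textit{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{BH} M. R. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

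\bibitem{CY} J. Cheeger and S.-T. Yau, \textit{A lower bound for the heat kernel}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem{CI} L. Coghlan and Y. Itokawa, \textit{A sphere theorem for reverse volume pinching on even-dimensional manifolds}, Proc. Amer. Math. Soc. \textbf{111} (1991).

\bibitem{Cr} C. B. Croke, \textit{Some isoperimetric inequalities and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980).

\bibitem{DGM} A. Debiard, B. Gaveau, and E. Mazet, \textit{Th\'eor\`emes de comparaison en g\'eom\'etrie riemannienne}, Publ. Res. Inst. Math. Sci. \textbf{12} (1976).

\bibitem{F} T. Fujioka, \textit{Noncritical maps on geodesically complete spaces with curvature bounded above}, Ann. Global Anal. Geom. \textbf{62} (2022).

\bibitem{GM} M. Gromov and V. D. Milman, \textit{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983).

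\bibitem{Ki} B. Kirchheim, \textit{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994).

\bibitem{LN:geod} A. Lytchak and K. Nagano, \textit{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem{LN:top} A. Lytchak and K. Nagano, \textit{Topological regularity of spaces with an upper curvature bound}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{N:two} K. Nagano, \textit{A sphere theorem for 2-dimensional CAT(1)-spaces}, Pacific J. Math. \textbf{206} (2002).

\bibitem{N:vol} K. Nagano, \textit{Volume pinching theorems for CAT(1) spaces}, Amer. J. Math. \textbf{144} (2022), 267--285; arXiv:1810.13056.

\bibitem{Ne} M. H. A. Newman, \textit{The engulfing theorem for topological manifolds}, Ann. of Math. (2) \textbf{84} (1966).

\end{thebibliography}

\end{document}
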